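\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title{Arithmetic progressions of regular surfaces of general type\\
on every line $K^2=9\chi-k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every line $K^2=9\chi-k$ a positive proportion of the lattice points
are invariants of minimal surfaces of general type.
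More precisely, for every $k\ge 0$, every positive integer $\chi\ge 17k$ with
$\chi\equiv 17k \pmod{20}$ occurs.
In particular, there are surfaces with $K^2=9\chi-1$ for $\chi=17,37,57,\ldots$.
The surfaces contain no rational or elliptic curves, and apart from finitely many pairs
$(k,\chi)$ they can be chosen with $q=0$.
They are Galois $\ZZ_2^3$-covers of base changes of a single surface with $21$ nodes,
which is fibred in curves of genus $4$.
\end{abstract}

\section{Introduction}
The invariants of a minimal complex surface of general type are positive integers satisfying
$2\chi-6\le K^2\le 9\chi$.
The geography problem asks which pairs $(\chi,K^2)$ in this region occur
(cf.~\cite[Chapter~VII]{BHPV}).
Persson realized the pairs with $K^2\le 8\chi$ outside a few lines (cf.~\cite{Persson}).
Z.~Chen went on to the surfaces of positive index and confined the missing pairs to a strip along
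the Bogomolov--Miyaoka--Yau line $K^2=9\chi$ (cf.~\cite{Chen1} and \cite{Chen2}).
In terms of the integer
\[k:=9\chi-K^2,\]
his results leave open the lines with $k\le 347$, or those with $k\le 121$ if finitely many pairs are disregarded.
At the other end, the line $k=0$ is filled by the \'etale covers of the Cartwright--Steger surface
(cf.~\cite{CS}).

The lines with small positive $k$ are hard to reach, because the usual ways of producing infinitely
many surfaces from one do not preserve $k$.
An \'etale cover of degree $d$ multiplies $k$ by $d$, and branching along a fibre increases it further.
Sommese used base changes of a ball quotient of Hirzebruch to show that $K^2/\chi$ comes
arbitrarily close to $9$ (cf.~\cite{Sommese} and \cite{Hirzebruch}),
and Roulleau and Urz\'ua obtained the same conclusion for simply connected surfaces (cf.~\cite{RU}).
These theorems concern the ratio $K^2/\chi$, and not the difference $k$.
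Individual regular surfaces with small $k$ are known.
Fake quadrics have $k=\chi=1$, and Baykur recently found a surface with $k=6$, $\chi=7$ and finite
fundamental group (cf.~\cite[Remark~5.3]{Baykur}).

In this article we ask whether every line $K^2=9\chi-k$ has a positive proportion of its lattice
points realized, and whether this can be done with regular surfaces.
Both answers are affirmative, with a proportion independent of $k$.

\begin{thm}\label{thm:main}
Let $k$ and $n$ be integers with $0\le k\le n$ and $n\ge 1$.
Then there is a smooth minimal surface $X$ of general type with
\[\chi(\O_X)=20n-3k\quad\text{and}\quad K_X^2=180n-28k=9\chi(\O_X)-k,\]
which has the following properties:
\begin{enumerate}[\upshape (a)]
\item $X$ contains no curve of geometric genus $0$ or $1$, and so $K_X$ is ample;
\item if $n\ge 9$, then $q(X)=0$.
\end{enumerate}
\end{thm}

A regular surface with $K^2=9\chi-k$ has $h^{1,1}=p_g+k+1$.
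So the theorem can also be read as a statement on Hodge numbers close to the bound $h^{1,1}\ge p_g+1$.

\begin{cor}\label{cor:hodge}
Fix $k\ge 0$. For every sufficiently large integer $p\equiv 17k-1\pmod{20}$, there is a surface
with ample canonical divisor and with $q=0$, $p_g=p$ and $h^{1,1}=p+k+1$.
In particular, the values of $\chi$ taken by regular minimal surfaces of general type
on the line $K^2=9\chi-k$ have lower density at least $\frac1{20}$.
\end{cor}

We outline the construction.
In Section~2 we describe a genus $4$ fibration $S\to\PP^1$ whose fibres contain $21$ nodal curves
and three curves of genus $2$, all pairwise disjoint.
A smooth cover which is ramified to order two over all of them blows down to a ball quotient.
If instead the cover leaves eight sheets over a genus $2$ curve unramified, then $k$ goes up by exactly one.
The difficulty is to leave such a curve unramified while still branching over the five nodal curves in the same fibre,
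since each unramified sheet over a nodal curve would raise $k$ by $\frac98$.
A base change cannot separate these curves.
In Section~3 we find even sets which do so.
They exist because $24$ is large compared with the rank $34$ of the unimodular lattice $H^2(S,\ZZ)$.
They provide three commuting involutions, and the resulting covers are studied in Section~4.
The irregularity is computed in Section~5.

The fibration belongs to the geometry of Hirzebruch's ball quotient attached to the complete quadrangle
and of its quotients (cf.~\cite{Hirzebruch}, \cite{Ishida} and \cite{BHH}).
The dimension count for even sets is Beauville's (cf.~\cite{Beauville}), and the passage from a binary code to a
Galois cover follows \cite{DMP} (see also \cite{Pardini}).

Theorem~\ref{thm:main} does not solve the whole geography problem.
It gives one residue class modulo $20$ on each line, and we do not know whether all large $\chi$ occur for $k=1$.

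\paragraph{Notation and conventions}
We work over $\CC$.
A nodal curve is a smooth rational curve with self intersection number $-2$; it contracts to a node.
The topological Euler number is denoted by $e$.
A meridian of a curve on a surface is a small loop around a general point of the curve.

\section{A fibration in curves of genus $4$}

\subsection{The equation}
Let the rotation group $A_5$ of the icosahedron act on the Riemann sphere, and let $H\cong\ZZ_2^2$
be a subgroup.
Consider the map of degree $15$
\[J\colon \PP^1=\PP^1/H\longrightarrow \PP^1/A_5=\PP^1,\]
normalized so that the centres of the faces, the midpoints of the edges and the vertices lie over
$0$, $1$ and $\infty$ respectively.
The group $H$ acts freely on the $20$ centres and on the $12$ vertices.
On the $30$ midpoints it has three orbits of length $2$ and six of length $4$.
Hence there are pairwise coprime binary forms $P,Q,U,V$ without multiple roots, of degrees $5,6,3,3$, such that
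\begin{equation}\label{eq:J}
J=P^3/U^5\quad\text{and}\quad P^3-VQ^2=U^5.
\end{equation}
Let $u_1,u_2,u_3$ be the zeros of $U$ and let $v_1,v_2,v_3$ be the zeros of $V$.
We call these six points \emph{special}.

\begin{rem}\label{rem:arc}
The three axes of $H$ meet six edges, and every vertex lies on one of these edges.
The image of half of such an edge is an arc in $\PP^1/H$.
So each $u_i$ is joined to some $v_j$ by an arc which $J$ maps homeomorphically onto $[1,\infty]$.
\end{rem}

Set $L:=\O_{\PP^1}(2)$, $a:=-3PV^5\in H^0(L^{10})$ and $b:=2QV^8\in H^0(L^{15})$. By \eqref{eq:J},
\begin{equation}\label{eq:disc}
4a^3+27b^2=-108\,V^{15}U^5.
\end{equation}
Let $Y$ be the surface
\begin{equation}\label{eq:Y}
y^5=x^3+axz^{10}+bz^{15}
\end{equation}
in the $\PP(1,3,5)$-bundle over $\PP^1$ whose coordinates $z,y,x$ take values in $\O, L^3, L^5$.
It avoids the singular locus of the bundle.
The locus $z=0$ is a section of $Y\to\PP^1$, along which the fibres are smooth.
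From now on we set $z=1$.
Away from the special points, the fibres are smooth curves of genus $4$.

Let $f\colon S\to\PP^1$ be the relatively minimal smooth model of $Y$, let $F$ be a general fibre
and let $O$ be the section coming from $z=0$.
Multiplication of $y$ by a primitive fifth root of unity defines an automorphism $\sigma$ of $S$
of order $5$, with $f\circ\sigma=f$.

\subsection{The singular fibres and the invariants}

\begin{lem}\label{lem:fibres}
For $i=1,2,3$, the fibres of $f$ over $u_i$ and $v_i$ are as follows.
\begin{enumerate}[\upshape (a)]
\item $f^*u_i=2E_i+R_i+N_{i1}+\cdots+N_{i5}$.
      Here $E_i$ is a smooth rational curve, $R_i$ is a smooth curve of genus $2$ with $R_i^2=-2$ and $K_SR_i=4$,
      and the $N_{ij}$ are nodal curves, which $\sigma$ permutes transitively.
      The curves $R_i,N_{i1},\ldots,N_{i5}$ are disjoint, and each meets $E_i$ transversely at one point.
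\item $f^*v_i=2\Gamma_i+N_i'+N_i''$.
      Here $\Gamma_i$ is a smooth curve of genus $2$, and $N_i',N_i''$ are disjoint nodal curves,
      each meeting $\Gamma_i$ transversely at one point.
\end{enumerate}
\end{lem}
\begin{proof}
Let $t$ be a local coordinate at the special point.

At $u_i$ we have $a\ne0$, so the cubic has one double root and one simple root.
The fibre of $Y$ is irreducible.
Its normalization is a cyclic quintuple cover of $\PP^1$ with three branch points, and has genus $2$.
By \eqref{eq:disc}, the surface $Y$ has one singular point on this fibre.
After translating $x$ and rescaling $x$ and $y$ by units, its equation is
\begin{equation}\label{eq:singu}
x^2=y^5+t^5.
\end{equation}
This is a double plane branched along five concurrent lines.
Blow up the origin of the plane. The exceptional curve belongs to the branch locus,
and we blow up the five points where it meets the lines.
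The double cover is then smooth.
The first exceptional curve gives a rational curve $E_i$ with $E_i^2=-3$, on which $t$ vanishes to order $2$.
The other five give nodal curves, on which $t$ vanishes to order $1$.
The automorphism $\sigma$ permutes them as it permutes the lines.
The line $t=0$ is not a branch line, so the strict transform $R_i$ of the fibre is smooth,
meets $E_i$ transversely once and misses the nodal curves.
From $R_i\cdot f^*u_i=0$ we get $R_i^2=-2$, and then $K_SR_i=4$ by adjunction.

At $v_i$ the equation is
\begin{equation}\label{eq:singv}
y^5=x^3+a_0(t)t^5x+b_0(t)t^8,\qquad a_0(0)b_0(0)\neq0.
\end{equation}
The substitution $t=w^2$, $x=w^5x_1$, $y=w^3y_1$ gives
$y_1^5=x_1^3+a_0(w^2)x_1+wb_0(w^2)$, which is a family of smooth curves of genus $4$.
Near $v_i$, the surface $Y$ is birational to the quotient of this family by the involution
$(w,x_1,y_1)\mapsto(-w,-x_1,-y_1)$.
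There are exactly two fixed points, namely the origin and the point at infinity of the fibre $w=0$.
So the quotient of this fibre has genus $2$, and resolving the two nodes gives the fibre in (b).

Neither fibre contains a $(-1)$-curve, so these are the fibres of $S$.
\end{proof}

\begin{prop}\label{prop:S}
We have $e(S)=36$, $\chi(\O_S)=4$ and $K_S^2=12$.
\end{prop}
\begin{proof}
The fibres in Lemma~\ref{lem:fibres} have Euler numbers $4$ and $0$, while $e(F)=-6$.
Thus $e(S)=-12+3\cdot10+3\cdot6=36$.

Every fibre of $Y$ is a curve of degree $15$ in $\PP(1,3,5)$ and has dualizing sheaf $\O(6)$.
The products of $dx/y^4$ with $1,y,x,y^2$ form a basis of its sections.
Hence the direct image of $\omega_{Y/\PP^1}$ is $L^7\oplus L^4\oplus L^2\oplus L$, which has degree $28$.
By relative duality, $\chi(\O_Y)=28-3=25$.

To obtain $\chi(\O_S)$, we subtract the geometric genera of the six singular points of $Y$.
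We use the formula of \cite{MT}: an isolated singularity of a surface in $\CC^3$ whose Newton boundary is
nondegenerate and meets the three axes has geometric genus equal to the number of points of $\ZZ_{>0}^3$
on or below the Newton boundary.
In \eqref{eq:singu} and \eqref{eq:singv}, each compact face is a simplex which carries only the monomials
at its vertices, so the formula applies.
Let $(i,j,l)$ denote the exponents of $(x,y,t)$.
For \eqref{eq:singu}, the only point is $(1,1,1)$.
For \eqref{eq:singv}, we count the points with $5i+3j+2l\le15$ or $15i+8j+5l\le 40$. They are
\[(1,1,1),\ (1,1,2),\ (1,1,3),\ (1,2,1),\ (1,2,2),\ (2,1,1).\]
Hence $\chi(\O_S)=25-3\cdot1-3\cdot6=4$, and Noether's formula gives $K_S^2=12$.
\end{proof}

\subsection{The fundamental group}

\begin{lem}\label{lem:pi1}
Let $\varphi\colon B\to\PP^1$ be a finite map with $B\cong\PP^1$.
Assume that all the branch points of $\varphi$ are special and that some $u_i$ is not a branch point.
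Then the smooth projective models of $S\times_{\PP^1}B$ are simply connected.
In particular, $S$ is simply connected and $b_2(S)=34$.
\end{lem}
\begin{proof}
Let $S'$ be a resolution of $S\times_{\PP^1}B$ which is an isomorphism over the smooth locus.
The fibration $S'\to B$ has a section and $B$ is simply connected.
So the fundamental group of a smooth fibre surjects onto $\pi_1(S')$.

Put $x=(PV^5)^{1/2}\xi$. Up to a nonzero factor, the cubic in \eqref{eq:Y} becomes
\[\xi^3-3\xi+2s,\qquad\text{where } s^2=VQ^2/P^3=1-1/J.\]
Take the arc from some $v_j$ to $u_i$ given by Remark~\ref{rem:arc}, and choose on it a point $t_0$ close to $v_j$.
We may assume that $s=s_0$ is small and positive at $t_0$.
The cubic then has three real roots $\xi_1<\xi_2<\xi_3$.
The affine fibre over $t_0$ retracts onto the inverse image of $[\xi_1,\xi_3]$.
This is the union of the inverse images $\Theta_1$ of $[\xi_1,\xi_2]$ and $\Theta_2$ of $[\xi_2,\xi_3]$,
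which are connected graphs with one common point.
So it suffices to show that $\pi_1(\Theta_1)$ and $\pi_1(\Theta_2)$ have trivial images in $\pi_1(S')$.

We use two paths from $t_0$ to $u_i$.
The first one follows the arc. Along it $s$ increases to $1$ and $[\xi_2,\xi_3]$ shrinks to a point.
The second one turns once around $v_j$ and then follows the arc.
Since $s^2$ has a simple zero at $v_j$, the parameter $s$ moves along a small half circle to $-s_0$
and then decreases to $-1$. So $[\xi_1,\xi_2]$ shrinks to a point.

Lift both paths to $B$, starting from one point over $t_0$.
The lifts end at points where $\varphi$ is unramified.
Therefore each of $\Theta_1$ and $\Theta_2$ can be moved in $S'$ into an arbitrarily small neighbourhood of the
exceptional divisor of a singularity \eqref{eq:singu}.
This divisor is a tree of smooth rational curves, so it has simply connected neighbourhoods.
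\end{proof}

\section{Even sets}
Let $\cD$ be the set consisting of the three curves $R_i$ and the $21$ nodal curves $N_{ij},N_i',N_i''$.
These are all the components of multiplicity one of the singular fibres.
They are pairwise disjoint, and each has self intersection number $-2$.
Let $S^\circ$ be the complement of their union and let
\[\cC:=\ker\bigl(\FF_2^{\cD}\to H^2(S,\FF_2)\bigr)\]
be the code of even subsets of $\cD$.
Since $H^1(S,\FF_2)=0$, the Gysin sequence identifies $\cC$ with $H^1(S^\circ,\FF_2)$.
The value of a word on a meridian of $D\in\cD$ is its coordinate at $D$.

The automorphism $\sigma$ acts on $\cC$.
Recall that representations of $\ZZ_5$ over $\FF_2$ are semisimple, and that the only nontrivial
irreducible one is the $4$-dimensional space of words of even weight in $\FF_2^5$.

\begin{lem}\label{lem:code}
The code $\cC$ contains a nontrivial irreducible $\sigma$-submodule.
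\end{lem}
\begin{proof}
The image of $\FF_2^{\cD}$ is totally isotropic for the intersection form on $H^2(S,\FF_2)$.
This form is nondegenerate, and it has rank $34$ by Lemma~\ref{lem:pi1}.
Hence $\dim\cC\ge24-17=7$.

Let $w\in\cC$ be $\sigma$-invariant.
For each $i$, it contains all or none of $N_{i1},\ldots,N_{i5}$.
The intersection numbers of $w$ with $E_i$ and $\Gamma_i$ are even.
So, in each singular fibre, $w$ contains all or none of the curves of $\cD$.
The section $O$ meets each singular fibre once, in a curve of $\cD$.
Thus $w$ involves an even number of the six singular fibres.
It follows that the invariant part of $\cC$ has dimension at most $5$, and it is a proper subspace.
\end{proof}

From now on we write $G:=\ZZ_2^3$, with additive notation.

\begin{prop}\label{prop:psi}
After renumbering $u_1,u_2,u_3$, there is a homomorphism $\psi\colon\pi_1(S^\circ)\to G$ with the following properties,
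where $g(D)$ denotes the value of $\psi$ on a meridian of $D\in\cD$:
\begin{enumerate}[\upshape (a)]
\item $g(R_i)=g(N_i')=g(N_i'')=0$ for $i=1,2,3$;
\item $g(N_{1j})\neq0$ for $j=1,\ldots,5$;
\item the restriction of $\psi$ to $\pi_1(F)$ is surjective.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M\subset\cC$ be a submodule as in Lemma~\ref{lem:code}.
The coordinate at a $\sigma$-invariant curve is an invariant linear form, so it vanishes on $M$.
Hence the words of $M$ involve only the curves $N_{ij}$.
After renumbering, the projection of $M$ to the coordinates at $N_{11},\ldots,N_{15}$ is nonzero.
By irreducibility, it is an isomorphism onto the space of words of even weight.

Let $M_0\subset M$ be the $3$-dimensional subspace which corresponds to the span of
$(1,1,0,0,0)$, $(0,0,1,1,0)$ and $(0,0,0,1,1)$.
Identify $G$ with $\mathrm{Hom}(M_0,\FF_2)$.
The inclusion $M_0\subset H^1(S^\circ,\FF_2)$ defines $\psi$, and $g(D)$ is the coordinate at $D$,
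regarded as a linear form on $M_0$.
This gives (a) and (b).

For (c), assume that $w\in M_0$ restricts to zero on $F$.
On the union of the smooth fibres, $w$ is then pulled back from the base, so it is $\sigma$-invariant there.
The restriction of $H^1(S^\circ,\FF_2)$ to this Zariski open set is injective.
Thus $w$ is $\sigma$-invariant, and so $w=0$.
\end{proof}

\section{The covers}
Let $\Sigma$ be the surface obtained from $S$ by contracting the $21$ nodal curves of $\cD$.
We keep the names $R_i,E_i,\Gamma_i$ for the images of these curves, and we set $R:=R_1+R_2+R_3$.
By Lemma~\ref{lem:fibres} and Proposition~\ref{prop:S},
\begin{equation}\label{eq:Sigma}
K_\Sigma^2=12,\quad e(\Sigma)=15,\quad K_\Sigma R_i=4,\quad R_i^2=-2,\quad e(R_i)=-2.
\end{equation}
Throughout this section we fix $k$ and $n$ as in Theorem~\ref{thm:main}.

\subsection{The construction}
We first choose a base change.
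Let $A$ be the elliptic curve which is the double cover of $\PP^1$ branched at $u_2,u_3,v_2,v_3$,
with origin at a ramification point.
Take any isogeny $A'\to A$ of degree $n$. It induces a map of degree $n$
\[\varphi\colon B:=A'/\{\pm1\}\longrightarrow A/\{\pm1\}=\PP^1,\qquad B\cong\PP^1.\]
This map is unramified away from $u_2,u_3,v_2,v_3$.
Over these four points the ramification index is $2$, except at the images of the four points of order
at most $2$ of $A'$, where it is $1$.

Let $\Lambda\subset B$ be the set of points which lie over special points and at which $\varphi$ is unramified.
It consists of $n$ points over $u_1$, $n$ points over $v_1$ and four further points.
Choose a set $\Lambda_0$ of $k$ points over $u_1$.
We say that a function $\alpha\colon\Lambda\to G$ is \emph{admissible} if:
\begin{enumerate}[\upshape (i)]
\item $\sum_{\lambda\in\Lambda}\alpha(\lambda)=0$;
\item $\alpha(\lambda)=0$ if and only if $\lambda\in\Lambda_0$;
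\item $\alpha(\lambda)\ne g(N)$ for every nodal curve $N$ in the fibre of $f$ over $\varphi(\lambda)$.
\end{enumerate}

\begin{lem}\label{lem:alpha}
Let $\lambda',\lambda''\in\Lambda$ be distinct points lying over $\{v_1,v_2,v_3\}$.
Every function on $\Lambda\setminus\{\lambda',\lambda''\}$ which satisfies {\upshape (ii)} and {\upshape (iii)}
extends to an admissible function. Moreover, admissible functions exist.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:psi}~(a), the conditions (ii) and (iii) at a point over $v_i$ only require a nonzero value.
Every element of $G$ is a sum of two nonzero elements. This proves the first statement.

Such points $\lambda',\lambda''$ exist: take two points over $v_1$ if $n\ge2$, and the points over $v_1,v_2$ if $n=1$.
At a point of $\Lambda_0$, the value $0$ satisfies (iii) by Proposition~\ref{prop:psi}~(b).
At any other point, at most six of the eight elements of $G$ are forbidden.
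\end{proof}

Let $T$ be the normalization of $\Sigma\times_{\PP^1}B$.
Let $B^\circ\subset B$ be the complement of the inverse image of the special points,
and let $T^\circ\subset T$ be the part over $B^\circ$.
Fix an admissible function $\alpha$.
By (i), there is a homomorphism $\pi_1(B^\circ)\to G$ which sends a loop around $\lambda\in\Lambda$ to $\alpha(\lambda)$
and the loops around the other punctures to $0$. We call it $\alpha$ too.
Pulling back $\psi$ and $\alpha$, we get a homomorphism
\[\psi+\alpha\colon\pi_1(T^\circ)\longrightarrow G.\]
By Proposition~\ref{prop:psi}~(c), it is already surjective on the fundamental group of a fibre.

Let $X$ be the normalization of $T$ in the corresponding \'etale cover of $T^\circ$.
Then $X$ is an irreducible normal projective surface with $X/G=T$.
It has a fibration $h\colon X\to B$ with connected fibres, and a finite map $\pi\colon X\to\Sigma$ of degree $8n$.

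\begin{lem}\label{lem:local}
\begin{enumerate}[\upshape (a)]
\item The surface $X$ is smooth. The map $\pi$ is \'etale away from $R$ and the nodes.
      At every point over a node, it is locally the quotient map $\CC^2\to\CC^2/\{\pm1\}$.
\item We have $\pi^*R=2R'+R''$, where $R'$ and $R''$ are disjoint smooth curves, \'etale over $R$.
      The curve $R''$ has degree $8k$ over $R_1$ and degree $0$ over $R_2$ and $R_3$.
\item The fibre of $h$ over every point of $\Lambda\setminus\Lambda_0$ is divisible by $2$.
\end{enumerate}
\end{lem}
\begin{proof}
Over the smooth fibres of $\Sigma$, the map $\pi$ is \'etale by construction.
Let $p\in\Sigma$ lie on a singular fibre, and let $\Pi$ be the local fundamental group at $p$ of the complement of this fibre.
Let $p'\in\pi^{-1}(p)$ and $\lambda:=h(p')$.
The germ of $\pi$ at $p'$ is determined by a subgroup $\Pi'\subset\Pi$, which we now compute.

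First assume that $p$ is the node obtained from a nodal curve $N$.
The germ of $\Sigma$ is $\CC^2/\{\pm1\}$ and the fibre is supported on the image of a line.
The group $\Pi$ is infinite cyclic, generated by a meridian $\mu$ of $N$, and $\mu$ winds once around the special point.
If $\varphi$ is ramified at $\lambda$, the base change selects the subgroup $\langle\mu^2\rangle$,
and $\psi+\alpha$ is trivial on it.
If $\lambda\in\Lambda$, then $\psi+\alpha$ sends $\mu$ to $g(N)+\alpha(\lambda)$, which has order $2$ by (iii).
In both cases $\Pi'=\langle\mu^2\rangle$, and the germ of $\pi$ is $\CC^2\to\CC^2/\{\pm1\}$.

At the other points, $\Sigma$ is smooth and the fibre has normal crossings.
So $\Pi$ is free abelian on the meridians of the one or two components through $p$.
A meridian of $E_i$ or $\Gamma_i$ winds twice around the special point and is killed by $\psi$,
so it always belongs to $\Pi'$.
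A meridian $\mu$ of $R_i$ winds once and is also killed by $\psi$.
Thus $\mu^2$ always belongs to $\Pi'$, while $\mu\in\Pi'$ exactly when $\lambda\in\Lambda$ and $\alpha(\lambda)=0$,
that is, when $\lambda\in\Lambda_0$.
Hence the germ of $\pi$ is either an isomorphism or a double cover branched along $R_i$.
Over a point of $R$, the first case occurs exactly in the $k$ fibres over $\Lambda_0$, and each of these contributes $8$ sheets.
This proves (a) and (b).
Assertion (c) follows, because the fibres of $\Sigma$ over the special points are $2E_i+R_i$ and $2\Gamma_i$.
\end{proof}

\subsection{The invariants}

\begin{prop}\label{prop:invariants}
We have $K_X^2=180n-28k$, $e(X)=60n-8k$ and $\chi(\O_X)=20n-3k$.
\end{prop}
\begin{proof}
Let $r$ be the sum of the degrees of $R'$ over $R_1$, $R_2$ and $R_3$.
Lemma~\ref{lem:local}~(b) gives $2r+8k=24n$, so $r=12n-4k$.
By \eqref{eq:Sigma},
\[\pi^*K_\Sigma\cdot R'=4r,\qquad R'^2=\tfrac12\,\pi^*R\cdot R'=-r,\qquad e(R')=-2r.\]
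Since $K_X=\pi^*K_\Sigma+R'$, we get $K_X^2=8n\cdot12+8r-r=180n-28k$.
Each of the $21$ nodes has $4n$ inverse images. Therefore
\[e(X)=8n\cdot15-21\cdot4n-e(R')=36n+2r=60n-8k.\]
The value of $\chi(\O_X)$ follows from Noether's formula.
\end{proof}

\begin{prop}\label{prop:curves}
Every irreducible curve on $X$ has geometric genus at least $2$.
The surface $X$ is minimal of general type, and $K_X$ is ample.
\end{prop}
\begin{proof}
Suppose that a smooth connected curve has a map of degree $d$ to $\PP^1$, all of whose ramification indices over
five given points are even.
By the Hurwitz formula, its canonical divisor has degree at least $-2d+\frac52d>0$, so its genus is at least $2$.
We use this observation twice.

Let $C\subset X$ be an irreducible curve.
The set $\Lambda\setminus\Lambda_0$ has $2n+4-k\ge5$ elements.
So if $C$ dominates $B$, the observation applies to its normalization by Lemma~\ref{lem:local}~(c).
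Otherwise $\pi(C)$ is a smooth fibre or one of the curves $R_i,\Gamma_i,E_i$.
All of these except $E_i$ have genus at least $2$.
The curve $E_i$ passes through five nodes, and near each of them it is the image of a line in $\CC^2$.
So if $\pi(C)=E_i$, the observation applies by Lemma~\ref{lem:local}~(a).

In particular, $X$ contains no rational curve, and so $K_X$ is nef.
Since $K_X^2\ge152n>0$, the surface $X$ is of general type.
As it has no nodal curves, $K_X$ is ample.
\end{proof}

\begin{rem}\label{rem:ball}
Regard $\Sigma$ as an orbifold, with isotropy of order $2$ at the nodes and along $R$.
Its Chern numbers are $(K_\Sigma+\frac12R)^2=\frac{45}2$ and $15-\frac{21}2+3=\frac{15}2$, and their ratio is $3$.
For $k=0$ the map $\pi$ is an orbifold covering and $X$ is a ball quotient.
For $k>0$ the whole difference $9\chi(\O_X)-K_X^2$ comes from the curve $R''$.
This curve stays in $k$ fibres as $n$ grows, which explains why the difference does not depend on $n$.
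\end{rem}

\section{The irregularity}
The Chern numbers of $X$ do not depend on the admissible function $\alpha$.
We use this freedom to make $X$ regular.

\begin{prop}\label{prop:regular}
If $n\ge9$, there is an admissible function $\alpha$ for which $q(X)=0$.
\end{prop}
\begin{proof}
We decompose $H^1(X,\QQ)$ according to the characters $\eta\colon G\to\{\pm1\}$.
The invariant part is $H^1(T,\QQ)$.
It vanishes by Lemma~\ref{lem:pi1}, because $T$ is normal and $u_1$ is not a branch point of $\varphi$.

Now let $\eta$ be one of the seven nontrivial characters.
The character $\eta\circ\psi$ defines a local system of rank one on $T^\circ$.
Let $\mathbb{V}_\eta$ be its first higher direct image on $B^\circ$. It does not depend on $\alpha$.
The fibres of $T^\circ$ have genus $4$, and $\eta\circ\psi$ is nontrivial on them by Proposition~\ref{prop:psi}~(c).
So the zeroth direct image vanishes and $\mathbb{V}_\eta$ has rank $6$.
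The restriction of $H^1(X,\QQ)$ to $h^{-1}(B^\circ)$ is injective.
Thus the Leray spectral sequence gives an inclusion
\begin{equation}\label{eq:leray}
H^1(X,\QQ)^\eta\subset H^0\bigl(B^\circ,\mathbb{V}_\eta\otimes(\eta\circ\alpha)\bigr).
\end{equation}
Let $\mathcal{E}_\eta$ be the set of characters $\varepsilon\colon\pi_1(B^\circ)\to\{\pm1\}$ with
$H^0(B^\circ,\mathbb{V}_\eta\otimes\varepsilon)\ne0$.
Each of them gives an eigenvector for the monodromy of $\mathbb{V}_\eta$, and eigenvectors with distinct characters
are linearly independent.
Hence $\mathcal{E}_\eta$ has at most $6$ elements.
By \eqref{eq:leray}, it suffices to find an admissible $\alpha$ with $\eta\circ\alpha\notin\mathcal{E}_\eta$
for all nontrivial $\eta$.

Let $\lambda_1,\ldots,\lambda_n$ be the points over $v_1$.
By Lemma~\ref{lem:alpha}, each of the $7^{n-2}$ sequences of $n-2$ nonzero elements of $G$
occurs as $(\alpha(\lambda_1),\ldots,\alpha(\lambda_{n-2}))$ for some admissible $\alpha$.
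For given $\eta$ and $\varepsilon\in\mathcal{E}_\eta$, the equality $\eta\circ\alpha=\varepsilon$
prescribes each $\eta(\alpha(\lambda_j))$, and so it allows at most $4^{n-2}$ of these sequences.
In total, at most $7\cdot6\cdot4^{n-2}$ sequences have to be avoided.
Since $(7/4)^7>42$, this number is less than $7^{n-2}$ for $n\ge9$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:hodge}]
Let $X$ be the surface of Section~4, where $\alpha$ is given by Proposition~\ref{prop:regular} if $n\ge9$
and by Lemma~\ref{lem:alpha} otherwise.
It has the required invariants by Proposition~\ref{prop:invariants}.
It is minimal of general type and satisfies (a) by Proposition~\ref{prop:curves},
and it satisfies (b) by the choice of $\alpha$.

For the corollary, write $p+1=20n-3k$. If $p$ is large, then $n\ge\max(k,9)$.
The surface $X$ then has $q=0$, $p_g=p$ and $h^{1,1}=e(X)-2-2p=p+k+1$.
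\end{proof}

\begin{thebibliography}{BHPV04}

\bibitem[BHPV04]{BHPV}
W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven,
\emph{Compact complex surfaces}, second edition, Springer, Berlin, 2004.

\bibitem[BHH87]{BHH}
G.~Barthel, F.~Hirzebruch and T.~H\"ofer,
\emph{Geradenkonfigurationen und algebraische Fl\"achen}, Vieweg, Braunschweig, 1987.

\bibitem[Ba26]{Baykur}
R.~\.{I}.~Baykur,
\emph{Small exotic 4-manifolds with signature zero}, arXiv:2611.39081.

\bibitem[Be80]{Beauville}
A.~Beauville,
\emph{Sur le nombre maximum de points doubles d'une surface dans $\PP^3$ $(\mu(5)=31)$},
Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980, 207--215.

\bibitem[CS10]{CS}
D.~Cartwright and T.~Steger,
\emph{Enumeration of the 50 fake projective planes},
C.~R.~Math. Acad. Sci. Paris \textbf{348} (2010), 11--13.

\bibitem[Ch87]{Chen1}
Z.~Chen,
\emph{On the geography of surfaces. Simply connected minimal surfaces with positive index},
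Math. Ann. \textbf{277} (1987), 141--164.

\bibitem[Ch91]{Chen2}
Z.~Chen,
\emph{The existence of algebraic surfaces with preassigned Chern numbers},
Math. Z. \textbf{206} (1991), 241--254.

\bibitem[DMP02]{DMP}
I.~Dolgachev, M.~Mendes Lopes and R.~Pardini,
\emph{Rational surfaces with many nodes},
Compositio Math. \textbf{132} (2002), 349--363.

\bibitem[Hi83]{Hirzebruch}
F.~Hirzebruch,
\emph{Arrangements of lines and algebraic surfaces},
Arithmetic and geometry, Vol.~II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 113--140.

\bibitem[Is83]{Ishida}
M.-N.~Ishida,
\emph{The irregularities of Hirzebruch's examples of surfaces of general type with $c_1^2=3c_2$},
Math. Ann. \textbf{262} (1983), 407--420.

\bibitem[MT80]{MT}
M.~Merle and B.~Teissier,
\emph{Conditions d'adjonction, d'apr\`es Du Val},
S\'eminaire sur les singularit\'es des surfaces, Lecture Notes in Math. \textbf{777}, Springer, 1980, 229--245.

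\bibitem[Pa91]{Pardini}
R.~Pardini,
\emph{Abelian covers of algebraic varieties},
J.~Reine Angew. Math. \textbf{417} (1991), 191--213.

\bibitem[Pe81]{Persson}
U.~Persson,
\emph{Chern invariants of surfaces of general type},
Compositio Math. \textbf{43} (1981), 3--58.

\bibitem[RU15]{RU}
X.~Roulleau and G.~Urz\'ua,
\emph{Chern slopes of simply connected complex surfaces of general type are dense in $[2,3]$},
Ann. of Math. (2) \textbf{182} (2015), 287--306.

\bibitem[So84]{Sommese}
A.~J.~Sommese,
\emph{On the density of ratios of Chern numbers of algebraic surfaces},
Math. Ann. \textbf{268} (1984), 207--221.

\end{thebibliography}

\end{document}
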